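# The near-critical Ising–Kac model in two and three dimensions: tightness in every volume, the Φ⁴₃ limit, and the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hairer and Iberti proved that the near-critical Ising–Kac field is tight on a fixed two-dimensional torus. We prove tightness in dimensions two and three, throughout the critical window, uniformly over all tori and all infinite-volume Gibbs states. We deduce that the Gibbs measures on the three-dimensional torus converge to the $\Phi^4_3$ measure. We also prove the predicted logarithmic corrections to the critical temperature, with their exact coefficients, in both dimensions. The main tool is a pair of skeleton inequalities that involve two different temperatures.

## 1. Introduction

### 1.1 The model

Let $d\in\{2,3\}$. Let $\mathfrak K\ge0$ be radial, Lipschitz and compactly supported on $\mathbb R^d$, with $\int\mathfrak K=1$ and $\int|x|^2\mathfrak K=2d$. Let $J$ be the probability distribution on $\mathbb Z^d$ with $J(0)=0$ and $J(i)\propto\mathfrak K(\gamma i)$ for $i\ne0$. The Ising–Kac model has weight $\exp(\frac\beta2\sum_{i,j}J(i-j)\sigma_i\sigma_j)$. We write $\beta_c(\gamma)$ for its threshold for spontaneous magnetisation.

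Put
$$\delta=\gamma^{d/(4-d)},\qquad \varepsilon=\gamma\delta,\qquad\text{so that }\varepsilon^d=\delta^4 .$$
We place the spins on $\varepsilon\mathbb Z^d$, or on a torus $\varepsilon\mathbb Z^d/L\mathbb Z^d$ with $L\in\varepsilon\mathbb N$ and $L\ge1$. Lattice integrals, convolutions and $L^p$ norms refer to $\int f=\delta^4\sum_xf(x)$. The convolution identity is $\mathsf I=\delta^{-4}1_{\{0\}}$. Define
$$K(x)=\delta^{-4}J(x/\varepsilon),\qquad \phi=\sigma/\delta,\qquad X=K*\phi,\qquad \mathcal Lf=\delta^{-2}(f-K*f).$$
The kernel $K$ has mass one and range $O(\delta)$. We extend $X$ to $\mathbb R^d$ by making it constant on lattice cells, and periodic in the torus case.

For $1\le\mu\le1/\delta$, the free propagator is
$$D_\mu=\delta^2\sum_{n\ge1}(1-\delta^2\mu^2)^{n-1}K^{*n},\qquad \mathcal LD_\mu+\mu^2K*D_\mu=K,\qquad \int D_\mu=\mu^{-2}. \tag{1.1}$$
On the infinite lattice let $\mathfrak c_1=K*D_1(0)$ and $\mathfrak c_2=\int D_1^3$. The critical window is
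$$\beta(A)=1+\delta^2\big(\mathfrak c_1-\tfrac23\mathfrak c_2+A\big),\qquad A\in\mathbb R .$$
For $d=2$ this is the window of [HI], up to a bounded shift of $A$. Constants $c,C$ depend only on $\mathfrak K$, and never on $L$. The parameter $\gamma$ is always small enough.

### 1.2 Previous results

**Two dimensions.** Hairer and Iberti [HI] proved tightness and convergence to $\Phi^4_2$ for every $A$, on one fixed torus. They used the dynamical limit of Mourrat and Weber [MW]. In infinite volume, Cassandro, Marra and Presutti [CMP1] treated sufficiently negative $A$.

**Three dimensions.** Grazieschi, Matetski and Weber [GMW] proved that the Glauber dynamics on a torus converges to the dynamical $\Phi^4_3$ model, provided that the initial conditions converge. This gives no bound on the Gibbs measure, and I know of no earlier tightness result for it. See [CY] for a recent account of the subject.

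**Critical temperature.** Thouless [T] predicted logarithmic corrections in both dimensions; see also [L]. For $d=2$, [CMP1] gives a lower bound on $\beta_c-1$ of order $\gamma^2\log\gamma^{-1}$. The upper bounds known to me [BZ, CMP2] are powers of $\gamma$ that do not reach this order.

### 1.3 New results

**Theorem 1.** On every torus, for $|A|\le\delta^{-1/2}/10$ and $\beta=\beta(A)$,
$$\sup_x\big|\langle X_0\phi_x\rangle-D_1(x)\big|\le C(1+|A|).$$

**Theorem 2 (tightness).** Fix $A\in\mathbb R$. Let $\mathcal G_\gamma$ consist of all torus Gibbs measures and all infinite-volume Gibbs states with $0\le\beta\le\beta(A)$.

(a) For all $\alpha<1-d/2$, $1\le q<\infty$ and $\psi\in C_c^\infty(\mathbb R^d)$,
$$\limsup_{\gamma\to0}\ \sup_{\mathbb P\in\mathcal G_\gamma}\mathbb E\|\psi X\|_{\mathcal C^\alpha}^q<\infty .$$
Hence the laws of $X$ are tight in $\mathcal C^\alpha_{\rm loc}(\mathbb R^d)$.

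(b) Every limit point as $\gamma\to0$ satisfies $\mathbb P(|X(f)|>t)\le C_fe^{-c_ft^4}$ for each test function $f$. The constants may depend on $A$.

(c) No limit point of torus measures or of plus states at $\beta(A)$ is Gaussian.

**Theorem 3 (the $\Phi^4_3$ limit).** In the setting of [GMW], recalled in Section 6, and for every $A\in\mathbb R$, the law of $X$ under the Gibbs measure converges to the $\Phi^4_3$ measure. The convergence holds in $\mathcal C^\alpha(\mathbb T^3)$ for every $\alpha<-1/2$.

**Theorem 4 (critical temperature).** We have $\beta(-C)\le\beta_c(\gamma)\le\beta\big(C(1+\mathfrak c_2)^{3/4}\big)$. In particular,
$$\beta_c(\gamma)=1+\frac1{2\pi}\gamma^2\log\gamma^{-1}+O(\gamma^2)\qquad(d=2),$$
$$\beta_c(\gamma)=1+\sum_{n\ge2}J^{*n}(0)-\frac1{8\pi^2}\gamma^6\log\gamma^{-1}+O\big(\gamma^6(\log\gamma^{-1})^{3/4}\big)\qquad(d=3).$$

Here $J^{*n}(0)$ is the $n$-step return probability of the walk with step law $J$. In terms of the range $R^2=\sum|i|^2J(i)$, the logarithmic terms are $\frac2\pi R^{-2}\log R$ and $-\frac{27}{\pi^2}R^{-6}\log R$. They agree with the predicted coefficients $2/\pi$ and $-2.74$ quoted in [L].

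Only Theorem 3 uses the dynamics. We do not prove uniqueness of the infinite-volume limit points. For $d=3$ we expect the error in Theorem 4 to be $O(\gamma^6)$, and we prove this only for the lower bound.

### 1.4 Method

Brydges, Fröhlich and Sokal [BFS] constructed weakly coupled $\varphi^4_3$ from skeleton inequalities and a continuity argument. We follow their scheme, using Aizenman's random currents [A] to obtain the inequalities.

The new point is that some lines of each diagram can be taken at a higher temperature. These lines stay integrable when the model itself is ordered, which removes the weak-coupling restriction. The upper bound in Theorem 4 combines an argument in the spirit of Aizenman and Graham [AGra] with the comparison of derivatives of Aizenman and Grimmett [AGri].

## 2. The free propagator

The distribution $J$ dominates a fixed multiple of the uniform distribution on a cube of side $c/\gamma$. Hence
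$$|\hat K(k)|\le\exp\big(-c\min(\delta^2|k|^2,1)\big),\qquad k\in[-\pi/\varepsilon,\pi/\varepsilon]^d. \tag{2.1}$$
Also $\|K\|_2^2\le\|K\|_\infty\le C\delta^{-d}$. On the infinite lattice, Fourier inversion gives $K^{*n}(x)\le C(\delta^2n)^{-d/2}$. Splitting the walk into two halves and applying Hoeffding's inequality adds a factor $\exp(-c|x|^2/(\delta^2n))$. Summing over $n$ gives
$$D_\mu(x)\le C\mu^{d-2}e^{-c\mu|x|}\,\omega(\mu|x|+\mu\delta), \tag{2.2}$$
where $\omega(r)=\log(2+1/r)$ for $d=2$ and $\omega(r)=1+1/r$ for $d=3$.

On a torus, $D_\mu$ is the periodisation of this function. Since $\mu L\ge1$, (2.2) still holds, with $|x|$ the torus distance. From (2.1) we also get
$$|\hat D_\mu(k)|\le C(\mu^2+|k|^2)^{-1}+C\delta^2|\hat K(k)|. \tag{2.3}$$

**Lemma 5.** On any torus, let $D=D_\mu$ and $\Pi=D^3-(\int D^3)K$.

(a) $\|D\|_\infty\le C/\delta$, and $\|D\|_p\le C\mu^{1-3/p}$ for $1\le p\le8/3$.

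(b) $\|D-D_1\|_\infty+|K*D(0)-\mathfrak c_1|+|\int D^3-\mathfrak c_2|\le C\mu$.

(c) $\|D(\cdot+y)-D\|_p\le C\mu^{1-3/p}(\mu|y|+\mu\delta)^{1/4}$ for $p=1,2$.

(d) $\|D*\Pi\|_p\le C\mu^{1-3/p}$ for $p=1,2$.

(e) If $\mu\delta\le c$, then $\mu^2K*D(x)\ge c\mu^d$ for $|x|\le c/\mu$.

*Proof.* Part (a) follows from (2.2), since $d-2-d/p\le1-3/p$.

(b) We have $-\partial D/\partial(\mu^2)=D*D\le\|D\|_2^2\le C/\mu$. Integrating gives $\|D-D_1\|_\infty\le C\mu$. By (2.2), periodisation changes $D_1$ by $O(1)$ on a fundamental domain. Finally, use $|\int f^3-\int g^3|\le2\|f-g\|_\infty(\|f\|_2^2+\|g\|_2^2)$.

(c) Let $r=\mu|y|+\mu\delta$. By (a) we may assume $r\le1$. Parseval's identity and (2.3) give $\|D(\cdot+y)-D\|_2^2\le C\mu^{d-4}r$. For $p=1$, use Cauchy–Schwarz on the ball of radius $r^{-1/6}/\mu$ and (2.2) outside it.

(d) Since $\int\Pi=0$, we have $D*\Pi=\int\Pi(y)\big(D(\cdot-y)-D\big)dy$. By (2.2), $\int D^3\le C\log(2/(\mu\delta))$ and $\int|\Pi(y)|(\mu|y|+\mu\delta)^{1/4}dy\le C$. Now apply (c).

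(e) It suffices to work on the infinite lattice. Let $n$ be even and $t=\delta^2n$. Since $\hat K\ge1-C\delta^2|k|^2$, we have $K^{*n}(0)\ge ct^{-d/2}$. By (2.1),
$$|K^{*n}(x)-K^{*n}(0)|\le Ct^{-d/2-1}(|x|^2+\delta^2).$$
Sum over even $n$ with $\mu^{-2}\le t\le2\mu^{-2}$. ∎

**Lemma 6.** For $d=2$, $\mathfrak c_1=\frac1{2\pi}\log\gamma^{-1}+O(1)$ and $\mathfrak c_2=O(1)$. For $d=3$, $\mathfrak c_1\asymp1/\delta$ and
$$\delta^2\mathfrak c_1=\sum_{n\ge2}J^{*n}(0)+O(\gamma^6),\qquad \mathfrak c_2=\frac3{16\pi^2}\log\gamma^{-1}+O(1).$$

*Proof.* We have $\delta^{-2}(1-\hat K)=v|k|^2+O(\delta^2|k|^4)$ with $v=1+O(\gamma)$. Thus $\hat D_1=(1+v|k|^2)^{-1}+O(\delta^2)$ for $|k|\le2/\delta$, while $|\hat D_1|\le C\delta^2|\hat K|$ for $|k|\ge1/\delta$.

Let $Y$ be the kernel of $(1-v\Delta)^{-1}$ on $\mathbb R^d$. Let $Y_\delta$ be obtained from it by a smooth Fourier cutoff between $1/\delta$ and $2/\delta$. Then $\|D_1-Y_\delta\|_2^2\le C\delta^{4-d}$.

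For $d=2$ this gives $\mathfrak c_1=\int KY_\delta+O(1)=\frac1{2\pi v}\log\delta^{-1}+O(1)$. The bound on $\mathfrak c_2$ follows from (2.2).

For $d=3$, both $\|D_1\|_4^2$ and $\|Y_\delta\|_4^2$ are $O(\delta^{-1/2})$, so $\mathfrak c_2=\int Y_\delta^3+O(1)$. This lattice sum equals the Lebesgue integral, by Poisson summation. We have $|Y_\delta|\le C/\delta$, and for $|x|\ge\delta$,
$$Y_\delta(x)=\frac{e^{-|x|/\sqrt v}}{4\pi v|x|}+O(\delta|x|^{-2}).$$
Hence $\mathfrak c_2=(16\pi^2v^3)^{-1}\log\delta^{-1}+O(1)$.

Finally, $\delta^2\mathfrak c_1=\sum_{n\ge2}(1-\delta^2)^{n-2}J^{*n}(0)$. The claims about $\mathfrak c_1$ follow from $J^{*n}(0)\le C\delta n^{-3/2}$ and $J^{*2}(0)\ge c\delta$. ∎

In particular, $0\le\beta(-\delta^{-2})\le C\delta$ in both dimensions.

## 3. Correlation inequalities

### 3.1 General ferromagnets

Consider a finite zero-field Ising ferromagnet. We use the Griffiths, FKG and GHS inequalities. We also use Newman's Gaussian inequality [N]: an even correlation is at most the sum over pairings of the products of two-point functions.

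Write $\langle\cdot\rangle_V$ for the model restricted to a set $V$ of sites, with the spins outside $V$ **set to zero**. Put $g^V_{xy}=\langle\sigma_x\sigma_y\rangle_V$, and omit $V$ for the full model. Then
$$g^V_{xy}-g^{V\setminus S}_{xy}\le\sum_{z\in S}g_{xz}g_{zy}. \tag{3.1}$$
To see this, remove one site $z\in V$ at a time. The case $z\in\{x,y\}$ is trivial. Otherwise $g^V_{xy}-g^V_{xz}g^V_{zy}$ is the covariance of $\sigma_x,\sigma_y$ given $\sigma_z=1$, and GHS bounds it by $g_{xy}^{V\setminus\{z\}}$.

We use the random current representation [A]. Let $Z_V$ be the total weight of sourceless currents on $V$. Consider pairs of currents on $V$ with sources $\{x\}\triangle\{y\}$ and $\emptyset$. Let $w^V_{xy}(S)$ be $Z_V^{-2}$ times the weight of those pairs for which the cluster of $x$ in the sum of the two currents is $S$. Set $w^V_{xy}=0$ unless $x,y\in V$.

The measure $w^V_{xy}$ has mass $g^V_{xy}$, and the switching lemma gives
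$$w^V_{xy}(z\in S)=g^V_{xz}g^V_{zy}. \tag{3.2}$$
Moreover, $w^V_{xy}(S)$ is $Z_{V\setminus S}^2/Z_V^2$ times a factor that depends only on $S,x,y$. So, for disjoint $S$ and $S'$,
$$w_{xy}(S)\,w^{S^c}_{uv}(S')=w_{uv}(S')\,w_{xy}^{S'^c}(S). \tag{3.3}$$

By switching, the covariance $\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle_V$ is the normalised weight of the pairs with sources $\{x\}\triangle\{y\}\triangle\{u\}\triangle\{v\}$ and $\emptyset$ in which $x$ is not connected to $y$. By parity, the cluster of $x$ then contains exactly one of $u,v$. Therefore
$$\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle_V=\sum_Sw^V_{xu}(S)\,g^{V\setminus S}_{vy}+\sum_Sw^V_{xv}(S)\,g^{V\setminus S}_{uy}. \tag{3.4}$$

Equations (3.2) and (3.3) give
$$\sum_Sw_{bb}(S)\,g_{xy}^{S^c}=w_{xy}(b\notin S)=g_{xy}-g_{xb}g_{by}. \tag{3.5}$$
They also give $w_{xy}(z,b\in S)=\sum_Sw_{bb}(S)\big(g_{xz}g_{zy}-g^{S^c}_{xz}g^{S^c}_{zy}\big)$. Changing one factor at a time and using (3.5), we recover a bound from [AD]:
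$$w_{xy}(z,b\in S)\le g_{xz}g_{zb}g_{by}+g_{xb}g_{bz}g_{zy}. \tag{3.6}$$

### 3.2 The Kac model

Until Section 5 we work on a torus. For use in Section 7, we allow the Gibbs weight to be multiplied by $\exp(\frac12\iint N(x-y)\phi_x\phi_y)$, where $N\ge0$ is even. The value $N(0)$ does not affect the measure, so we take it to be zero. The model with $N=0$ is called *unperturbed*.

The local field at $x$ is $\delta\tilde X_x$, where $\tilde X=\beta X+\delta^2N*\phi$. Define
$$G(x)=\langle\phi_0\phi_x\rangle,\qquad H=K*G,\qquad Q=K*H,\qquad T=Q(0)=\langle X_0^2\rangle,$$
$$F(x)=\langle X_0^3\phi_x\rangle,\qquad \chi=\int G,\qquad s=\int N,\qquad \tau=\delta^2\langle\tilde X_0^2\rangle .$$

**Lemma 7.** For some $\zeta\in[1-\tau,1]$,
$$\mathcal LG=\zeta\mathsf I+\delta^{-2}(\beta-1)H+N*G-\tfrac13\langle\tilde X_0^3\phi_\cdot\rangle+r,\qquad 0\le r\le2\delta^{-2}\tau^2\langle\tilde X_0\phi_\cdot\rangle. \tag{3.7}$$
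Moreover,
$$G\le\delta^2\mathsf I+\beta H+\delta^2N*G. \tag{3.8}$$
If $\tau\le1$, then for every $V$,
$$g^V_{vy}\ge1_{v\in V}\,(1-\tau)\beta\int K(v-b)\,g^V_{by}\,db. \tag{3.9}$$

*Proof.* Summing over $\sigma_0$ gives
$$g_{0y}=\langle\tanh(\delta\tilde X_0)\sigma_y\rangle+\zeta1_{y=0},\qquad \zeta=1-\langle\tanh^2(\delta\tilde X_0)\rangle .$$
The functions $t-\tanh t$, $\ \tanh t-t+t^3/3$ and $t-t^3/3+2t^5/15-\tanh t$ are odd and increasing. By FKG, each of them evaluated at $\delta\tilde X_0$ has nonnegative correlation with $\sigma_y$.

The first function gives (3.8). The third gives (3.7), using the Gaussian bound $\delta^4\langle\tilde X_0^5\phi_y\rangle\le15\tau^2\langle\tilde X_0\phi_y\rangle$. The second, applied at $v$ in the model on $V$, gives (3.9), using $\delta^2\langle\tilde X_v^3\phi_y\rangle_V\le3\tau\langle\tilde X_v\phi_y\rangle_V$. ∎

From now on, primes on $G,H,Q,T,\chi$ refer to the unperturbed model at an inverse temperature $\beta'\in[0,\beta]$.

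**Proposition 8 (two-temperature skeleton inequalities).** With $\rho=\beta^2e^{-\tau/2}$,
$$F\ge(T+2T')H-2(H'^2H)*G, \tag{3.10}$$
$$F\le3TH-2\rho\,(Q'^2H)*G+2\rho\,\Psi*G, \tag{3.11}$$
where
$$\Psi=H\big[(H'H)*(H'H)\big]+2H'\big[(Q'H)*(H'G)\big]+2Q'\big[(H'H)*(H'G)\big].$$

*Proof.* Put $Q^V(z)=\langle X_0X_z\rangle_V$ and $T^V=Q^V(0)$. Griffiths' inequality, followed by (3.1) in the primed model, gives
$$Q^{V\setminus S}(z)\ge Q'^{\,V\setminus S}(z)\ge Q'^{\,V}(z)-\delta^2\sum_{b\in S}H'(b)H'(z-b). \tag{3.12}$$
Let $W_y=\delta^{-2}\int K(u)\,w_{yu}\,du$. Averaging three of the points in (3.4) against $K$ gives
$$F(y)=TH(y)+2\sum_SW_y(S)\,T^{S^c}. \tag{3.13}$$
The measure $W_y$ has mass $H(y)$. By (3.2) and (3.6),
$$\begin{aligned}W_y(z\in S)&=\delta^2H(z)G(y-z),\\ W_y(z,b\in S)&\le\delta^4G(z-b)\big[H(z)G(y-b)+H(b)G(y-z)\big].\end{aligned} \tag{3.14}$$
By (3.12), $T^{S^c}\ge T'-\delta^2\sum_{b\in S}H'(b)^2$. Inserting this into (3.13) and recalling that $\delta^4\sum=\int$ proves (3.10).

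For (3.11), add the sites of $S$ to $S^c$ one at a time. Suppose that $z$ is added to $V\supset S^c$. This reweights the spins in $V$ by $\cosh(\delta\tilde X_z)$. Including the new spin in $X_0$ can only increase $\langle X_0^2\rangle$. Hence
$$T^{V\cup\{z\}}-T^V\ge\frac{\langle X_0^2;\cosh\delta\tilde X_z\rangle_V}{\langle\cosh\delta\tilde X_z\rangle_V}\ge\frac{\rho\delta^2}2\langle X_0^2;X_z^2\rangle_V .$$
In the numerator we expanded $\cosh$ and used Griffiths' second inequality. The denominator is at most $e^{\tau/2}$ by the Gaussian inequality.

By (3.4), $\langle X_0^2;X_z^2\rangle_V=2\sum_{S'}\tilde W(S')Q^{V\setminus S'}(z)$. Here $\tilde W$ has mass $Q^V(z)$, and $\tilde W(b\in S')\le\delta^2H(b)H(z-b)$. So (3.12) gives
$$\tfrac12\langle X_0^2;X_z^2\rangle_V\ge Q^V(z)\,Q'^{\,V}(z)-\big[(H'H)*(H'H)\big](z).$$
Next, $Q^VQ'^{\,V}\ge(Q'^{\,S^c})^2\ge Q'^2-2Q'(Q'-Q'^{\,S^c})$. Using (3.12) once more and summing over $z$, we obtain
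$$T-T^{S^c}\ge\rho\delta^2\sum_{z\in S}\Big(Q'(z)^2-\big[(H'H)*(H'H)\big](z)-2\delta^2Q'(z)\sum_{b\in S}H'(b)H'(z-b)\Big).$$
Write (3.13) as $F(y)=3TH(y)-2\sum_SW_y(S)(T-T^{S^c})$ and apply (3.14). This gives (3.11). ∎

## 4. The two-point function

**Proposition 9.** Suppose that
$$1\le\mu\le M\le\min(\mu^2,1/\delta),\qquad -\mu^2\le A\le M,\qquad s\le\min(M,\delta^{-1/2}).$$
Let $\beta=\beta(A)$, $\beta'=\beta(-\mu^2)$ and $D=D_\mu$. Assume that
$$\|H'-D\|_\infty\le\mu,\qquad \chi'\le2\mu^{-2},\qquad \|H-D\|_\infty\le M. \tag{4.1}$$
Put $E=T-\mathfrak c_1$ and $\mathsf e=\mu+M^3/\mu^4$. Then $|E|\le CM$, $\ \tau=\delta^2(\beta^2T+O(1))\le C\delta$, and
$$E/3-C\mathsf e\le A+s+\zeta/\chi\le E+C\mathsf e, \tag{4.2}$$
$$\|H-D-(A+\mu^2)D*H\|_\infty\le CM^2/\mu^2. \tag{4.3}$$

*Proof.* Write $\mathcal O(t)$ for a function bounded in absolute value by $f*G$, for some $f\ge0$ with $\|f\|_1\le Ct$. For example, $H=\mathcal O(1)$.

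*Step 1: reduction to $F$.* By (4.1) and Lemma 5, the functions $H,H',Q,Q'$ are at most $C/\delta$. Also $|E|\le CM$, $\ T'=\mathfrak c_1+O(\mu)$ and $|\beta-1|\le C\delta\mu$.

The field $Y=\delta^2N*\phi$ satisfies $|Y|\le\delta s\le\delta^{1/2}$. Hence $\langle X_0Y_0\rangle\le C$, which gives the estimate on $\tau$. Also $\langle Y_0\phi_\cdot\rangle=\mathcal O(\delta^{3/2})$. Applying the Gaussian inequality to the terms that contain $Y$ gives $\langle\tilde X_0^3\phi_\cdot\rangle=\beta^3F+\mathcal O(1)$.

Since $0\le F\le3TH$, we have $(\beta^3-1)F=\mathcal O(\mu)$. The remainder $r$ in (3.7) is $\mathcal O(1)$. By Lemma 5(b),
$$\mathcal LG=\zeta\mathsf I+N*G+\Big(\mathfrak c_1-\tfrac23\int D^3+A\Big)H-\tfrac13F+\mathcal O(\mu). \tag{4.4}$$
Finally, (3.8) and $G\le\delta^{-2}$ give
$$G\le\delta^2\mathsf I+C(D+M). \tag{4.5}$$

*Step 2: the diagrams.* The function $(H'-D)_+$ is at most $\mu$ and has integral at most $2\mu^{-2}$. So for $f\in\{H',Q'\}$ and $1\le p\le8/3$ we have $\|f\|_p\le C\mu^{1-3/p}$. Hölder's inequality gives
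$$\|f(D+M)\|_1\le CM\mu^{-2},\qquad \|f(D+M)\|_{4/3}\le CM\mu^{-5/4}.$$
Now use $H\le D+M$, (4.5), and Young's inequality $\|f_1*f_2\|_2\le\|f_1\|_{4/3}\|f_2\|_{4/3}$. The result is
$$\|\Psi\|_1\le C\Big(\mu^{-1/2}(M\mu^{-5/4})^2+M(M\mu^{-2})^2+1\Big)\le C\mathsf e .$$
The final $1$ accounts for the term $\delta^2\mathsf I$ in (4.5), since $\delta^2H'(0)\int H'Q'H\le C$.

By (1.1), $|K*D-D|\le\delta^2K+C\mu$. Hence $|f-D|\le\delta^2K+C\mu$ for both choices of $f$, and
$$\|f^2H-D^3\|_1\le M\|f\|_2^2+\int|f-D|(f+D)D\le CM/\mu\le C\mu .$$
Also $|\rho-1|\int D^3\le C\delta\mu\cdot\delta^{-1}=C\mu$. Proposition 8 therefore yields
$$(3\mathfrak c_1+E)H+\mathcal O(\mathsf e)\le F+2D^3*G\le(3\mathfrak c_1+3E)H+\mathcal O(\mathsf e).$$
When this is inserted into (4.4), the divergent constants cancel:
$$\begin{gathered}\mathcal LG=\zeta\mathsf I+N*G+\tfrac23\Pi*G+R,\\ (A-E)H+\mathcal O(\mathsf e)\le R\le(A-E/3)H+\mathcal O(\mathsf e).\end{gathered} \tag{4.6}$$

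*Step 3: consequences.* Integrate (4.6) over the torus. Since $\int\mathcal LG=\int\Pi=0$ and $\int H=\chi$, this gives (4.2).

Next, $\mathsf e\le2M$, so $R+N*G=AH+\mathcal O(M)$. Convolving (4.6) with $D$ and using (1.1) gives
$$H=\zeta D+(A+\mu^2)D*H+\tfrac23D*\Pi*G+D*\mathcal O(M).$$
By (4.5) and Lemma 5(a,d), $\|D*G\|_\infty\le CM/\mu^2$ and $\|D*\Pi*G\|_\infty\le C$. Also $(1-\zeta)\|D\|_\infty\le C$. This proves (4.3). ∎

We apply Proposition 9 twice: first at high temperature, and then in the whole window.

**Proposition 10.** There is a constant $\mu_0$ such that, for $\mu_0\le\mu\le1/\delta$, the unperturbed model at $\beta(-\mu^2)$ satisfies $\|H-D_\mu\|_\infty\le\mu$ and $\chi\le2\mu^{-2}$.

*Proof.* At $\mu=1/\delta$ we have $D_\mu=\delta^2K$ and $0\le\beta\le C\delta$. By (3.8), $\chi\le\delta^2/(1-\beta)$ and $0\le H-D_\mu\le\beta\|K\|_\infty\chi\le C$. So both inequalities hold strictly.

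Suppose that both hold at some $\mu$. Apply Proposition 9 with $A=-\mu^2$, $M=\mu$ and $N=0$, so that the primed and unprimed models coincide. It gives $\|H-D_\mu\|_\infty\le C$ and $1/\chi\ge\mu^2-C\mu$. For $\mu\ge\mu_0$ with $\mu_0$ large, both inequalities therefore hold strictly. On a finite torus all quantities are continuous in $\mu$, and the claim follows. ∎

**Proposition 11.** There is a constant $M_0$ with the following property. Let $M_0\le M\le\delta^{-1/2}$, $\ \mu=M^{3/5}$ and $|A|+s\le M/10$. Then (4.1) holds, and
$$H(x)\ge A-CM^{4/5}-CM(\mu|x|)^{1/4}. \tag{4.7}$$

*Proof.* The primed conditions in (4.1) hold by Proposition 10. Move linearly from the parameters $(-\mu^2,0)$ to $(A,N)$. Along this path, $A\ge-\mu^2$ and $A+s\le M/10$. At the start, $\|H-D\|_\infty\le\mu<M$.

Consider any point of the path where $\|H-D\|_\infty\le M$. Put $P=(A+\mu^2)D*H$. By (4.3),
$$H-D=P+O(M^{4/5}).$$
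The Fourier transform of $P$ is a nonnegative multiple of $\hat K^2\hat G$, so $0\le P\le P(0)$. By Lemma 5(a,c) and $H\le D+M$,
$$|P(x)-P(0)|\le CM(\mu|x|+\mu\delta)^{1/4}. \tag{4.8}$$
Lemma 5(b) gives $E=K*P(0)+O(M^{4/5})$. Since $\delta\le M^{-2}$, we conclude that
$$E=P(0)+O(M^{4/5}),\qquad P(0)=\|H-D\|_\infty+O(M^{4/5}). \tag{4.9}$$

Suppose that $\|H-D\|_\infty=M$ at this point. Since $\|(H-D)_+\|_2^2\le M\chi$,
$$M/2\le P(0)\le2\mu^2\|D\|_2\big(\|D\|_2+\sqrt{M\chi}\big)\le C\mu+C\mu^{3/2}\sqrt{M\chi}.$$
Hence $1/\chi\le C\mu^3/M=CM^{4/5}$. Also $\mathsf e=2M^{3/5}$. The left inequality in (4.2) now gives $M/3\le M/10+CM^{4/5}$, which is false when $M_0$ is large.

By continuity, $\|H-D\|_\infty<M$ on the whole path. The right inequality in (4.2) gives $E\ge A-C\mathsf e$. Together with (4.8) and (4.9), this proves (4.7). ∎

**Proof of Theorem 1.** Take $N=0$ and $M=\max(M_0,10|A|)$ in Proposition 11, and use Lemma 5(b). ∎

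## 5. Proof of Theorem 2

Raoufi [R] proved that, for irreducible ferromagnetic interactions on transitive amenable graphs, every invariant Gibbs state is a mixture of the plus and minus states. Thus the even torus correlations converge, as $L\to\infty$, to those of the plus state.

By Griffiths' inequalities, every Gibbs state at $\beta\le\beta(A)$ satisfies $|\mathbb E\sigma_B|\le\langle\sigma_B\rangle^+_{\beta(A)}$, where $\sigma_B=\prod_{x\in B}\sigma_x$. Torus correlations also increase with $\beta$. So, to bound even moments of $X(f)$ over $\mathcal G_\gamma$, it suffices to bound those of $X(|f|)$ on tori at $\beta(A)$. In this section constants may depend on $A$.

**Part (a).** Theorem 1 and (2.2) give $Q(x)\le C\omega(|x|+\delta)$. Let $\Delta_j$ be the Littlewood–Paley projections. Their kernels are Schwartz functions at scale $2^{-j}$, so the Gaussian inequality gives
$$\mathbb E|\Delta_j(\psi X)(x)|^{2p}\le C_{p,\psi}\,\omega(2^{-j})^p(1+|x|)^{-4}.$$
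Integrate over $x$ and sum over $j$. This bounds $\mathbb E\|\psi X\|^{2p}_{B^{\alpha'}_{2p,2p}}$ for every $\alpha'<1-d/2$. Besov embedding with $p$ large proves (a), and compact embedding gives tightness.

We also have $\mathbb E|X_x|^{2p}\le C_p\delta^{-p}$. On tori of bounded size, a union bound then gives
$$\delta^{-\alpha}\|X\|_\infty\to0\quad\text{in probability, for every }\alpha<-1/2. \tag{5.1}$$

**Part (b).** Fix $M$ in Proposition 11 so large that $\|H'\|_2^2\le1/6$. Tilt the torus measure by $e^{h\int\phi}$ with $h\ge0$. Let $m=\langle\phi_0\rangle_h$, $\ H_h(x)=\langle X_0\phi_x\rangle_h$ and $T_h=\langle X_0^2\rangle_h$. GHS gives $H_h\le H+m^2$.

Represent the field by a ghost spin $\mathfrak g$, so that $g_{x\mathfrak g}=\delta m$. The complement of a cluster that contains $\mathfrak g$ carries no field. The proof of (3.10) with $y=\mathfrak g$ therefore gives
$$\langle X_0^3\rangle_h\ge m\Big(T_h+2T'-2\int H'^2H_h\Big).$$
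Equation (3.5) with $b=\mathfrak g$, together with (3.2) and (3.12), gives $T_h-m^2\ge T'-m^2\|H'\|_2^2$. By the proof of Proposition 9, $T'=\mathfrak c_1+O(1)$ and $\int H'^2H=\mathfrak c_2+O(1)$. Hence
$$\langle X_0^3\rangle_h\ge m\big(3\mathfrak c_1-2\mathfrak c_2-C+m^2/2\big).$$

On the other hand, $\delta m\le\delta^3h+\langle\tanh\beta\delta X_0\rangle_h$. Expand as in Lemma 7 and use $\beta\ge1$ to get
$$\tfrac13\langle X_0^3\rangle_h\le h+\big(\mathfrak c_1-\tfrac23\mathfrak c_2+A+C\delta^2T_h^2\big)m .$$
Thus $m^3\le6h+Cm$ as long as $m^2\le1/\delta$. Since $m=0$ at $h=0$, continuity gives $m\le C(1+h^{1/3})$ for $0\le h\le1/\delta$. Integrating in $h$,
$$\log\langle e^{h\int\phi}\rangle\le CL^d(1+h^{4/3}).$$

Let $|f|\le1$ be supported in a cube of side $1/4$. Then $X(|f|)=\int\tilde f\phi$, where $0\le\tilde f\le1$ and the torus contains at least $L^d$ translates of $\tilde f$ with disjoint supports. FKG and Jensen's inequality give
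$$\langle e^{hX(|f|)}\rangle^{L^d}\le\langle e^{h\int\phi}\rangle .$$
So every limit point satisfies $\mathbb E\cosh(hX(f))\le e^{C(1+h^{4/3})}$ for all $h\ge0$. Chernoff's bound and a partition of unity prove (b).

**Part (c).** By (b), a Gaussian limit point would have $\operatorname{Var}X(f)=0$ for all $f$. The squared mean of $X$ is zero on tori. In the plus state it is at most $\inf_xQ(x)\le C$. For $f\ge0$ with $\int f=1$, Theorem 1 and the moment bounds show that every limit point has
$$\operatorname{Var}X(f)\ge\int_{\mathbb R^d}f\,(1-\Delta)^{-1}f-C .$$
The right side is positive when $f$ is concentrated enough. ∎

## 6. Proof of Theorem 3

Let $d=3$. As in [GMW], assume also that $\mathfrak K$ is smooth, takes values in $[0,1]$, and vanishes at $0$. Take the torus with $2\lfloor\gamma^{-4}\rfloor+1$ sites per side. A dilation by $1+O(\gamma^4)$ identifies it with a grid in $\mathbb T^3=[-1,1]^3$. We use two published results.

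**Convergence of the dynamics** [GMW]. Let $\beta=1+\gamma^6(\mathfrak C_\gamma+A)$, where $\mathfrak C_\gamma$ is the renormalisation constant of that paper. Let $-4/7<\alpha<\bar\alpha<-1/2$. Suppose that the initial fields are bounded in the discrete $\mathcal C^{\bar\alpha}$ norm and converge in the discrete $\mathcal C^\alpha$ norm to some $X^0\in\mathcal C^{\bar\alpha}$. Then the Glauber dynamics, sped up by $\gamma^{-6}$, converges in law in $D(\mathbb R_+,\mathcal D'(\mathbb T^3))$ to the renormalised solution of
$$\partial_tX=\Delta X-\tfrac13X^3+AX+\sqrt2\,\xi,\qquad X(0)=X^0. \tag{6.1}$$

Up to a bounded term, $\mathfrak C_\gamma$ is the usual tadpole-minus-sunset counterterm of the linearised dynamics. Write $\Omega=1+\delta^{-2}(1-\hat K)$, and let momentum integrals denote normalised sums over the dual torus. In our notation,
$$\mathfrak C_\gamma=\int\frac{\hat K^2}\Omega-2\iint\frac{\hat K(p)^2\hat K(q)^2\hat K(p+q)}{\Omega(p)\Omega(q)\,[\Omega(p)+\Omega(q)+\Omega(p+q)]}+O(1). \tag{6.2}$$
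The choice of infrared cutoff, here the $1$ in $\Omega$, affects only the bounded term.

**Ergodicity** [HS]. For every $A$, equation (6.1) has a unique invariant probability measure, the $\Phi^4_3$ measure.

We first match the two windows. We have $\hat D_1=(1+O(\delta^2))\hat K/\Omega$, and smoothness of $\mathfrak K$ gives $\int|\hat K|/\Omega\le C/\delta$. The first term in (6.2) is therefore $\mathfrak c_1+O(1)$.

Since $|\hat K^2-\hat K|\le\delta^2\Omega|\hat K|$, replacing the two squares in the second term by first powers costs at most $C\delta^2(\int|\hat K|/\Omega)^2=O(1)$. Symmetrising in $(p,q,-p-q)$ then turns that term into
$$-\tfrac23\iint\frac{\hat K(p)\hat K(q)\hat K(p+q)}{\Omega(p)\Omega(q)\Omega(p+q)}=-\tfrac23\mathfrak c_2+O(1).$$
Thus $\beta=\beta(A+O(1))$, and Theorem 2 applies.

We conclude as in [HI]. Take a subsequence along which the Gibbs laws converge. By Theorem 2, (5.1) and Skorokhod's theorem, we can couple the configurations so that, almost surely, $X\to X^0$ in $\mathcal C^{\bar\alpha}$ and $\delta^{-\bar\alpha}\|X\|_\infty\to0$.

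The discrete norms use lattice sums in place of integrals, and they freeze the scale weight below scale $\delta$. Both changes are controlled by $\delta^{-\bar\alpha}\|X\|_\infty$. So the hypothesis on the initial fields holds almost surely.

The stationary Glauber process therefore converges in law to the solution of (6.1) started from $X^0$. That solution is continuous in time, so the marginals at each fixed time converge. Hence the law of $X^0$ is invariant, and it is the $\Phi^4_3$ measure. ∎

## 7. Proof of Theorem 4

By Proposition 10 and Fatou's lemma, the plus-state two-point function is summable at $\beta(-\mu_0^2)$. This proves the lower bound.

For the upper bound, fix a small $\eta>0$ and then a large constant $A_\eta$. Set
$$A=A_\eta(1+\mathfrak c_2)^{3/4},\qquad \nu=\eta A^{2/3},\qquad \Gamma=\nu^2K*D_\nu .$$
Note that $\int\Gamma=1$. For $t\in[0,A]$, consider the torus model with
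$$\beta=\beta(5A-4t),\qquad N=t\Gamma .$$
Proposition 11 applies to all these models, with $M=50A$ and $\mu=M^{3/5}$. We show that correlations decrease along this path and that its endpoint is ordered.

**Step 1: $g_{xy}$ is nonincreasing in $t$.** By Proposition 9, $\tau\le\delta^2(\mathfrak c_1+CA)$. Since $\mathfrak c_1\le C/\delta$,
$$(1-\tau)\beta\ge1-C\delta^2(A+\mathfrak c_2)\ge\lambda:=1-\delta^2\nu^2/2,$$
provided that $A_\eta$ is large. This is the source of the exponent $3/4$.

Fix $x,y$ and define
$$\Theta(u,v)=\sum_Sw_{xu}(S)\,g^{S^c}_{vy},\qquad \theta(z)=\int\Theta(u,u+z)\,du .$$
By (3.4),
$$\frac d{dt}g_{xy}=\delta^{-2}\int(\Gamma-4K)\,\theta . \tag{7.1}$$
Using (3.2), Griffiths' inequality and (3.3) twice,
$$\sum_Sw_{xu}(S)1_{v\in S}\,g^{S^c}_{by}=\sum_{S'}w_{by}(S')\,g^{S'^c}_{xv}g^{S'^c}_{vu}\le g_{uv}\,\Theta(v,b).$$
Applying (3.9) with $V=S^c$ therefore gives
$$\Theta(u,v)\ge\lambda\int K(v-b)\Theta(u,b)\,db-g_{uv}\int K(v-b)\Theta(v,b)\,db .$$
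Integrate over $u$ with $v-u$ fixed. This yields $\theta\ge\lambda K*\theta-\delta^2G\int K\theta$, or equivalently
$$\mathcal L\theta+\nu^2K*\theta\ge\frac{\nu^2}2K*\theta-G\int K\theta .$$
Now integrate against $D_\nu$ and use (1.1):
$$\Big(1+\int D_\nu G\Big)\int K\theta\ge\frac12\int\Gamma\theta .$$
By (4.5), $\int D_\nu G\le C\big(\delta+(\mu\nu)^{-1/2}+A\nu^{-2}\big)\le1$. Hence $\int\Gamma\theta\le4\int K\theta$, and the derivative in (7.1) is nonpositive.

**Step 2: a Peierls estimate at $t=A$.** Denote this model by $\langle\cdot\rangle^\star$. Tile the lattice by cubes of side $\ell\asymp1/\nu$, small enough that Lemma 5(e) gives $\Gamma\ge c\nu^d$ between any two points of adjacent cubes. Let $\bar\phi_B$ be the average of $\phi$ over the cube $B$.

Consider first the unperturbed model at $\beta(A)$. The ratio $\mu/\nu\le C\eta^{-1}A^{-1/15}$ is small. So (3.9) and (4.7) give $G\ge H/2\ge A/4$ at these distances. In that model, $\langle\bar\phi_B\bar\phi_{B'}\rangle\ge A/4$ for adjacent cubes.

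Let $\mathcal E$ be a finite set of pairs of adjacent cubes, and take $L$ large enough to contain them. Put $U=\sum_{\{B,B'\}\in\mathcal E}\bar\phi_B\bar\phi_{B'}$ and $\kappa=cA\nu^{-d}$.

For $0\le r\le\kappa$, tilting $\langle\cdot\rangle^\star$ by $e^{-rU}$ removes only part of the couplings supplied by $N=A\Gamma$. The remaining couplings dominate those of the unperturbed model at $\beta(A)$. Griffiths' inequality gives
$$\frac d{dr}\log\langle e^{-rU}\rangle^\star\le-\frac A4|\mathcal E| .$$
Call a pair *bad* if $\bar\phi_B\bar\phi_{B'}\le0$. Then
$$\mathbb P^\star(\text{all pairs in }\mathcal E\text{ are bad})\le\langle e^{-\kappa U}\rangle^\star\le e^{-cA^2\nu^{-d}|\mathcal E|}\le e^{-c\eta^{-2}|\mathcal E|}, \tag{7.2}$$
with $c$ independent of $\eta$.

**Step 3: long-range order.** Pass to a subsequential limit $L\to\infty$ of $\mathbb P^\star$. It is flip-symmetric and satisfies FKG and (7.2). Consider a planar layer of cubes, identified with $\mathbb Z^2$.

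For small $\eta$, (7.2) and path counting show that there is almost surely no infinite dual path of bad pairs. They also show that a given cube is surrounded by a bad dual circuit with probability at most $1/8$. So any two distinct cubes $B,B'$ of the layer are joined by good pairs with probability at least $3/4$.

With $m_B=\sum_{x\in B}\sigma_x$, it follows that $\langle\operatorname{sgn}m_B\operatorname{sgn}m_{B'}\rangle^\star\ge1/2$. Both $\operatorname{sgn}m$ and $m-\operatorname{sgn}m$ are odd and nondecreasing on $\mathbb Z$. Hence FKG gives $\langle m_Bm_{B'}\rangle^\star\ge1/2$.

By Step 1, the plus state of the unperturbed model at $\beta(5A)$ also satisfies $\langle m_Bm_{B'}\rangle^+\ge1/2$, for arbitrarily distant cubes. Its spontaneous magnetisation is therefore positive, and $\beta_c(\gamma)\le\beta(5A)$. Lemma 6 converts the two bounds into the stated expansions. ∎
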